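\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage,times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{{\rm OPT}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\cut}{{\rm cut}}

\begin{document}
\title{On Routing Distortion and a Nearly Tight Lower Bound\\ for Oblivious Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two results about routes that are fixed before the traffic is known: a {\sl nearly tight lower bound for oblivious network design}, and an {\sl equivalence theorem} that expresses the competitive ratio as a notion of distortion.

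Bartal, Filtser and Neiman showed that one spanning tree can be nearly optimal both in total weight and in average distortion. Oblivious network design asks for the general form of such a compromise: one system of routes that is nearly optimal for every set of demands and every monotone subadditive load function. Gupta, Hajiaghayi and R\"acke (SODA 2006) achieved competitive ratio $O(\log^2 n)$, and the known lower bound was $\Omega(\log n)$. We show that their upper bound is optimal up to lower order factors: there are $n$-vertex graphs in which every oblivious routing has competitive ratio $\Omega(\log^2 n/(\log\log n)^6)$. This holds even when all demands have the same sink. For load functions that are norms we determine, up to the same factors, the whole tradeoff between the ratio and the number $k\le\log n$ of paths per pair: it is $\log^2 n/k$.

The equivalence theorem says that the ratio of a single-path routing to one sink equals the least Lipschitz constant of a map into $\ell_1$ that majorizes the incidence vectors of its paths. We bound this constant by a degree argument, in a graph built from a Kashin decomposition.
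\end{abstract}

\section{Introduction}

The routes of a network are often chosen once and then used under many different conditions. Which routes are good depends on how the cost of an edge grows with its traffic. If an edge is paid for once, then the cheapest way to connect all vertices is a Minimum Spanning Tree (MST). If it is paid for per message, then shortest paths are best. It is remarkable that these two goals can be reconciled. A Shallow Light Tree \cite{ABP92,KRY95} has nearly minimum weight and approximately preserves all distances from a root. Bartal, Filtser and Neiman \cite{BFN19}, building on \cite{ABN15}, constructed a spanning tree whose weight is within a factor $1+\rho$ of the MST and whose average distortion over all pairs is $O(1/\rho)$.

These theorems concern particular objectives. The general question behind them is how well one system of routes can serve {\em all} objectives at once. It was formalized by Gupta, Hajiaghayi and R\"acke \cite{GHR06} as {\em oblivious network design}. A route is fixed for every pair of vertices. An adversary then picks a set of commodities and a monotone subadditive {\em load function}, which determines the cost per unit length of an edge from the commodities that it carries. The cost of the fixed routes is compared with that of the best routes for this instance. The main theorem of \cite{GHR06} for total cost is that every $n$-vertex graph has an oblivious routing with competitive ratio $O(\log^2 n)$.

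One of the two logarithms is necessary, by the lower bound for online Steiner tree \cite{IW91,JLNRS05}. The status of the second one has been less clear. It arises because the algorithm needs $\Theta(\log n)$ trees in order to serve every vertex, and it disappears if the routes are random and the instance is fixed in advance \cite{AA97,FRT04}. To our knowledge, neither bound has been improved in the published literature. We show that the second logarithm is necessary as well, up to a power of $\log\log n$.

The load functions that we use have a simple meaning. The commodities are grouped into {\em scenarios}, only one of which is active at any time, and an edge must have enough capacity for its heaviest scenario. This is the standard cost of robust network design \cite{COSS07,GOS11}. We do not obtain the lower bound for the narrower class of loads that are concave functions of the total flow. In particular, our theorem does not settle the universal Steiner tree problem.

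\subsection{Competitive Ratio vs.\ Routing Distortion: An Equivalence Theorem}

Suppose that every vertex $x$ has a fixed path $P_x$ to a root $o$. Mapping $x$ to the incidence vector of $P_x$ embeds the graph into a weighted $\ell_1$ space. If the paths form a tree, then the Lipschitz constant of this map is the worst-case distortion of the tree, which can be as large as $n-1$.

We relax this quantity by allowing the vector of $x$ to be {\em larger} than the incidence vector of $P_x$. The least Lipschitz constant that can be achieved in this way is the {\em routing distortion} of the paths. We prove that it is exactly their competitive ratio over all instances with sink $o$, and that the ratio is always attained by a scenario load (Theorem~\ref{thm:equiv}). Thus a statement about all demands and all subadditive functions becomes a statement about a single embedding. We need no further information on the paths; in particular they need not form a tree.

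\subsection{A Nearly Tight Lower Bound}

Our main result is the following. Formal definitions appear in Section~\ref{sec:pre}.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there is an $n$-vertex weighted graph with the following properties.
\begin{enumerate}
\item Every oblivious routing has competitive ratio $\Omega\big(\log^2 n/(\log\log n)^6\big)$.
\item For every $k\ge1$, every $k$-path oblivious routing has competitive ratio $\Omega\big(\log^2 n/(k(\log\log n)^6)\big)$ already on scenario loads.
\end{enumerate}
Both bounds are witnessed by instances with a single sink and distinct sources.
\end{theorem}

The first part matches \cite{GHR06} up to the power of $\log\log n$. The second part is nearly tight too. Scenario loads are monotone norms, and for such loads the construction of \cite{GHR06} is easily adapted to give ratio $O(\log^2n/k)$ with $k\le\log n$ paths per pair (Theorem~\ref{thm:upper}). So $\log^{1-o(1)}n$ paths per pair are needed to reach ratio $O(\log n)$.

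\paragraph{Outline and Techniques.}
By the equivalence theorem, it suffices to construct a graph on $d^{O(d)}$ vertices in which the routing distortion $L$ is always about $d^2$. Our graph is a fine net of a thin neighborhood of a $d$-dimensional Euclidean ball, inside a suitable normed space of dimension $2d$.

The first ingredient is the choice of the norm. In Euclidean space, an $L$-Lipschitz map $\varphi$ into $\ell_1$ may have $\sum_e|\nabla\varphi_e|$ as large as $L\sqrt d$, because a typical direction sees only a $1/\sqrt d$ fraction of each gradient. We use a Kashin decomposition to add $3d$ directions with two properties. They create no significant shortcut between points of the ball, and yet {\em every} linear function varies along them, on average, at a constant fraction of its Euclidean slope. This forces $\sum_e|\nabla\varphi_e|=O(L)$.

The second ingredient is topological. Suppose for a moment that each path begins with a single edge of constant length. Map $x$ to the barycenter of the nearby edges, weighted by $\varphi(x)$. This map moves points only a little, so its Jacobian determinant cannot be uniformly small. Suppose also that all positive weights are of constant size. Where fewer than $d$ edges have positive weight, the determinant vanishes. Where at least $d$ edges do, the normalization divides the derivative by $d$, so its $d$ singular values sum to $O(L/d)$. Hence $L=\Omega(d^2)$.

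The main difficulty is that a path may consist of many tiny edges, and $\varphi(x)$ may be scattered over many more. The rank of the derivative is then meaningless. What remains true is that $\varphi(x)$ contains a curve, and a union of few curves lies close to a subspace of low dimension. We remove the scattered mass, one scale at a time, by hashing the edges into buckets and discarding the light buckets. This is done by an $\ell_1$-contraction, so the gradient bound is preserved. We stop at a scale where the remaining mass is large enough to make the derivative small, but is still concentrated near a subspace of low dimension.

\subsection{Related Work}

The case where the load is a concave function of the total flow is buy-at-bulk network design \cite{AA97}. For a known set of demands with a single sink, one tree approximates all concave functions within a constant \cite{GE05,GP12}. Universal Steiner trees, where the demands are unknown and each edge is paid for once, were introduced in \cite{JLNRS05}; see \cite{BCFHHR23} for polylogarithmic bounds in general graphs and \cite{BCK11} for logarithmic lower bounds against randomized algorithms. Better oblivious buy-at-bulk algorithms are known for minor-free graphs \cite{Fil24}.

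Probabilistic tree embeddings \cite{Bar96,FRT04} give expected ratio $O(\log n)$ on each fixed instance, and the same expected distortion was recently obtained with spanning trees \cite{Haj26}. Englert and R\"acke \cite{ER09} gave $O(\log n)$-competitive {\em fractional} oblivious routings for loads that are monotone norms. In robust network design the scenarios are known to the algorithm, and the worst-case gap between static and dynamic routing is $\Theta(\log n)$ \cite{GOS11}.

Several ideas in our proof have a history. The barycenter argument is a quantitative form of Lebesgue's covering theorem, in the spirit of Besicovitch's volume inequality. Topological lower bounds of a related kind were used for rounding schemes \cite{VDPRV22} and for universal TSP orders \cite{EM23}. Nearly Euclidean sections of $\ell_1$ serve as obstructions to Lipschitz extension in \cite{JL84}, and linear obstructions to extending maps into $\ell_1$ were applied to vertex sparsifiers in \cite{MM16}. Our hash functions are those of \cite{DIIM04}.

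\section{Preliminaries}\label{sec:pre}

Graphs $G=(V,E,w)$ are simple, connected and undirected, with positive weights. We write $w_{\min}$ for the smallest weight and $d_G$ for the shortest path metric. Paths are simple, and logarithms are to base $2$. For $u\in\R^E$ let $\|u\|_w=\sum_e w(e)|u_e|$. For $\psi:V\to\R$ and $e=\{x,y\}$ let $\partial_e\psi=|\psi(x)-\psi(y)|$. The Euclidean norm is denoted by $|\cdot|$, and $t_+=\max\{t,0\}$. The nuclear norm $\|A\|_*$ of a matrix is the sum of its singular values; in particular $\|ab^{\top}\|_*=|a||b|$.

\paragraph{Instances.}
An {\em instance} consists of a finite set $I$ of commodities, each with a source $s_i$ and a sink $t_i$, and a {\em load function} $\ell:\R_+^I\to\R_+$. The load function is monotone and subadditive, with $\ell(0)=0$. For $A\subseteq I$ we write $\ell(A)$ for its value on the indicator vector of $A$. If each commodity $i$ sends a unit flow, of which $F_i(e)$ passes through $e$, then the cost is
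\[
\sum_{e\in E}w(e)\cdot\ell\big((F_i(e))_{i\in I}\big)~.
\]
We denote by $\OPT$ the least cost when each commodity uses a single path. (Allowing the optimum to split flows would only strengthen our lower bounds.) A {\em scenario load} is given by a partition of $I$ into scenarios $I_1,\dots,I_r$ and by positive numbers $a_i$, and is defined as $\ell(F)=\max_{g}\sum_{i\in I_g}a_iF_i$.

\paragraph{Oblivious Routings.}
An {\em oblivious routing} assigns a unit flow to every pair of vertices, and this flow is used by every commodity with these endpoints. It is a {\em $k$-path} routing if each flow is a convex combination of at most $k$ paths. Its {\em competitive ratio} is the supremum, over all instances with $\OPT>0$, of its cost divided by $\OPT$.

\paragraph{Routing Distortion.}
A {\em path system} with root $o$ is a family $\mathcal P=(P_x)_{x\in V}$, where $P_x$ is a path from $x$ to $o$. Its competitive ratio is defined as above, over the instances in which all sinks equal $o$.

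\begin{definition}
A {\em majorant} of $\mathcal P$ is a map $\varphi:V\to[0,1]^E$ such that $\varphi(o)=0$, and $\varphi_e(x)=1$ whenever $e\in P_x$. The {\em routing distortion} of $\mathcal P$ is the least $L$ for which some majorant satisfies
\[
\|\varphi(x)-\varphi(y)\|_w\le L\cdot w(\{x,y\})\qquad\text{for all }\{x,y\}\in E~.
\]
\end{definition}

We use the following form of Kashin's theorem.

\begin{lemma}[\cite{Kas77,GG84}]\label{lem:kashin}
There is a constant $0<\kappa\le1$ such that, with probability tending to $1$ as $d\to\infty$, a uniformly random $2d$-dimensional subspace $K$ of $\R^{3d}$ satisfies $\|a\|_1\ge\kappa\sqrt{3d}\,|a|$ for all $a\in K$.
\end{lemma}

\section{Competitive Ratio vs.\ Routing Distortion}

This section shows that the two measures of a path system coincide.

\begin{theorem}\label{thm:equiv}
The competitive ratio of a path system equals its routing distortion, and is attained by an instance with a scenario load.
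\end{theorem}

The two inequalities are Lemmas~\ref{lem:easy} and~\ref{lem:dual} below. For an edge $e$, let $V_e=\{x: e\in P_x\}$.

\subsection{Routing Distortion Bounds the Competitive Ratio}

We begin with a standard cut argument, which is used again in Section~\ref{sec:upper}.

\begin{lemma}\label{lem:cut}
Fix an instance and an optimal solution, and let $B_e$ be the set of commodities whose optimal path uses $e$. Let $A\subseteq I$, and suppose that $\psi:V\to[0,1]$ takes the values $0$ and $1$ at the two endpoints of every commodity in $A$. Then $\ell(A)\le\sum_{e}\partial_e\psi\cdot\ell(B_e)$.
\end{lemma}
\begin{proof}
For $0<t<1$, the optimal path of each commodity in $A$ crosses the cut defined by $\{\psi>t\}$. By monotonicity and subadditivity, $\ell(A)$ is at most the sum of $\ell(B_e)$ over this cut. For uniformly random $t$, the edge $e$ is in the cut with probability $\partial_e\psi$.
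\end{proof}

\begin{lemma}\label{lem:easy}
A path system with routing distortion $L$ has competitive ratio at most $L$.
\end{lemma}
\begin{proof}
Let $\varphi$ be an optimal majorant. Apply Lemma~\ref{lem:cut} to $\varphi_e$ and the set $A_e$ of commodities with source in $V_e$. The cost of the path system is
\[
\sum_e w(e)\ell(A_e)\le\sum_{e'}\ell(B_{e'})\sum_e w(e)\,\partial_{e'}\varphi_e\le L\sum_{e'}w(e')\ell(B_{e'})=L\cdot\OPT~.\qedhere
\]
\end{proof}

\subsection{The Competitive Ratio Bounds Routing Distortion}

\begin{lemma}\label{lem:dual}
Let $\mathcal P$ have routing distortion $L$. There is an instance with sink $o$ and a scenario load, with one (possibly empty) scenario $I_e$ for each edge $e$, such that:
\begin{enumerate}
\item every commodity in $I_e$ has its source in $V_e$, and $\sum_e w(e)\sum_{i\in I_e}a_i=L$;
\item $\OPT\le1$;
\item $|I|\le|E|^2$ and $\sum_{i\in I}a_i\le|E|/w_{\min}$.
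\end{enumerate}
In particular, the cost of $\mathcal P$ on this instance is at least $L\cdot\OPT$.
\end{lemma}
\begin{proof}
Let $c$ range over the capacity vectors in $\R_+^E$ with $\|c\|_w=1$, and let $\varphi$ range over the majorants. Both sets are compact and convex. The expression below is linear in $c$ and convex in $\varphi$, so by the minimax theorem
\[
L=\min_\varphi\max_c\sum_{e'}c_{e'}\sum_e w(e)\,\partial_{e'}\varphi_e
=\max_c\sum_e w(e)\min_{\varphi_e}\sum_{e'}c_{e'}\,\partial_{e'}\varphi_e~.
\]
The inner minimum is over the functions $\varphi_e:V\to[0,1]$ that equal $1$ on $V_e$ and $0$ at $o$. By averaging over level sets, it equals the minimum capacity $\cut_c(V_e)$ of a cut separating $V_e$ from $o$. Fix a maximizing $c$.

For each $e$, take a flow of value $\cut_c(V_e)$ from $V_e$ to $o$ that respects the capacities $c$, and decompose it into at most $|E|$ paths. Each of these paths gives a commodity $i\in I_e$, whose source is the start of the path and whose coefficient $a_i$ is the flow on the path. This proves the first item. If every commodity is routed on its own path, then no scenario puts more than $c_{e'}$ on an edge $e'$, so $\OPT\le\|c\|_w=1$. The third item holds since $\cut_c(V_e)\le\sum_{e'}c_{e'}\le1/w_{\min}$. Finally, $\mathcal P$ sends all of $I_e$ through $e$, so its cost is at least $L$.
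\end{proof}

\begin{remark}
Suppose that $\mathcal P$ consists of the root paths of a spanning tree $T$. Then its routing distortion is at most the worst-case distortion of $T$, since the incidence vectors form a majorant. By Lemma~\ref{lem:easy}, it is at least the lightness of $T$ (its weight divided by that of an MST), and at least the distortion of every pair containing $o$.
\end{remark}

\subsection{Distinct Sources}

The instance of Lemma~\ref{lem:dual} may have many commodities with the same source. This can be avoided at a polynomial cost in the size of the graph. Given $G$ with $N\ge2$ vertices and root $o$, let $G^+$ be obtained by attaching $N^6$ new leaves to every vertex other than $o$, by edges of weight $w_{\min}/N^2$.

\begin{lemma}\label{lem:leaves}
Suppose that every path system of $G$ with root $o$ has routing distortion at least $L$. Then every path system of $G^+$ with root $o$ has cost at least $L$ on some instance with distinct sources, a scenario load, and $\OPT\le2$.
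\end{lemma}
\begin{proof}
Call an edge of $G$ {\em popular} for $x$ if it lies on the paths of at least $N^4$ of the new leaves at $x$. Fewer than $N^2\cdot N^4$ of these leaves use an edge of $G$ that is not popular for $x$. So the path of some leaf continues from $x$ along popular edges only. Let $P_x$ be this continuation.

Apply Lemma~\ref{lem:dual} to $(P_x)$. Move each commodity of $I_e$ from its source $x$ to a previously unused leaf at $x$ whose path contains $e$. This is possible because $e$ is popular for $x$ and there are at most $N^4$ commodities. All of $I_e$ still passes through $e$, so the cost is at least $L$. The leaf edges add at most $(w_{\min}/N^2)\sum_i a_i\le1$ to the optimum.
\end{proof}

\section{A Graph with Large Routing Distortion}

Throughout this section $d$ is a sufficiently large integer and $J=\lceil\log d\rceil$.

\begin{theorem}\label{thm:graph}
There is a weighted graph with at most $d^{13d}$ vertices and a root $o$, in which every path system has routing distortion $\Omega(d^2/J^4)$.
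\end{theorem}

The proof rests on a lemma about measures in Euclidean space. Let $\Omega$ be a finite set in which each element $\omega$ has a {\em location} $z_\omega\in\R^d$. A vector $\nu\in\R_+^\Omega$ is a {\em trace} if there is a piecewise constant map $t\mapsto\omega(t)$ from $[0,1/10]$ to $\Omega$ such that
\[
|z_{\omega(t)}-z_{\omega(t')}|\le|t-t'|+d^{-2}\qquad\text{for all }t,t'~,
\]
and $\nu_\omega$ is the Lebesgue measure of $\{t:\omega(t)=\omega\}$. In other words, a trace is a discretized curve.

\begin{lemma}\label{lem:main}
Let $\mu$ be a continuously differentiable map from $\{x\in\R^d:|x|<2\}$ to $\R_+^\Omega$. Suppose that for every $x$:
\begin{enumerate}
\item[(a)] $\|\mu(x)\|_1\le\tau$ and $\sum_\omega|\nabla\mu_\omega(x)|\le\tau$;
\item[(b)] $\mu_\omega(x)=0$ whenever $|z_\omega-x|>1/2$;
\item[(c)] there is a trace $\nu$ with $\sum_\omega(\nu_\omega-\mu_\omega(x))_+\le1/100$.
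\end{enumerate}
Then $\tau>d^2/(10^8J^4)$.
\end{lemma}

We first derive the theorem, and return to the lemma in Section~\ref{sec:lemma}.

\subsection{Proof of Theorem~\ref{thm:graph}}

\paragraph{The norm.}
Let $m=3d$, and take a random orthogonal decomposition $\R^m=K_1\oplus K_2\oplus K_3$ into subspaces of dimension $d$. By Lemma~\ref{lem:kashin}, we can fix it so that $\|a\|_1\ge\kappa\sqrt m\,|a|$ holds both on $K_1\oplus K_2$ and on $Y=K_1\oplus K_3$. Let $v_i$ be $\kappa\sqrt m$ times the orthogonal projection to $Y$ of the $i$-th standard basis vector. Define a norm on $Y$ by
\[
\|y\|=\min\Big\{\|t\|_1~:~t\in\R^m,~\sum_i t_iv_i=y\Big\}~.
\]
Clearly $\|v_i\|\le1$ and $|v_i|\le\sqrt m$. The choice $t=y/(\kappa\sqrt m)$ shows that $\|y\|\le|y|/\kappa$. The two key properties are
\begin{align}
\|x\|&\ge|x| &&\text{for all }x\in K_1~,\label{eq:noshort}\\
\frac1m\sum_{i=1}^m|\langle a,v_i\rangle|&\ge\kappa^2|a| &&\text{for all }a\in Y~.\label{eq:slope}
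\end{align}
To see \eqref{eq:noshort}, note that $\sum_it_iv_i=x$ means $t\in x/(\kappa\sqrt m)+K_2$. Hence $t\in K_1\oplus K_2$, and $\|t\|_1\ge\kappa\sqrt m\,|t|\ge|x|$. For \eqref{eq:slope}, the left hand side equals $\kappa\|a\|_1/\sqrt m$.

\paragraph{The graph.}
Let $\sigma=d^{-4}$ and $s=d^{-6}$, and consider the convex set
\[
Q=\{x+u~:~x\in K_1,~|x|\le3,~u\in K_3,~|u|\le\sigma\}~.
\]
Fix $o\in K_1$ with $|o|=3$. Let $V\ni o$ be a maximal subset of $Q$ whose points are at $\|\cdot\|$-distance at least $s$ from each other. Let $G$ be the complete graph on $V$ with $w(\{y,y'\})=\|y-y'\|$. All points of $Q$ have norm at most $4/\kappa$, so comparing volumes gives $|V|\le(1+8/(\kappa s))^{2d}\le d^{13d}$. For $y\in Q$ let $\hat y$ be a nearest point of $V$, with ties broken in a fixed order. Then $\|y-\hat y\|\le s$.

We identify $K_1$ with $\R^d$, and write $z(y)$ for the orthogonal projection of $y$ to $K_1$. By \eqref{eq:noshort},
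\begin{equation}\label{eq:proj}
|z(y)-z(y')|\le\|z(y)-z(y')\|\le\|y-y'\|+2\sigma/\kappa\qquad\text{for all }y,y'\in Q~.
\end{equation}

\paragraph{Smoothing a majorant.}
Let $\mathcal P$ be a path system with routing distortion $L$, and let $\varphi$ be an optimal majorant. We may assume that $L\le d^2$. Consider the random vector
\[
\xi=s\sum_{i=1}^m t_iv_i+\zeta~,
\]
where the $t_i$ are uniform in $[0,1]$, the vector $\zeta\in Y$ has a smooth density supported in $\{|\zeta|\le s\}$, and all are independent. Then $|\xi|\le s(m^{3/2}+1)\le\sigma/2$. Hence
\[
\bar\varphi(y)=\E\,\varphi\big(\widehat{y+\xi}\big)
\]
is well defined and smooth on a neighborhood, in $Y$, of $\{x\in K_1:|x|\le2\}$.

Let $\xi_i=\xi-st_iv_i$. Integrating over $t_i$, we find that the derivative of $\bar\varphi$ in direction $v_i$ is
\[
\frac1s\,\E\Big[\varphi\big(\widehat{y+\xi_i+sv_i}\big)-\varphi\big(\widehat{y+\xi_i}\big)\Big]~.
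\]
The two vertices here are at distance at most $3s$, so $\sum_ew(e)|\langle\nabla\bar\varphi_e,v_i\rangle|\le3L$. Average this over $i$, and apply \eqref{eq:slope} to each gradient separately. We obtain
\begin{equation}\label{eq:grad}
\sum_e w(e)\,|\nabla\bar\varphi_e(y)|\le3L/\kappa^2~.
\end{equation}
The same bound holds for the restriction of $\bar\varphi$ to $K_1$. Moreover, for $x\in K_1$ with $|x|\le 2$,
\begin{equation}\label{eq:close}
\|\bar\varphi(x)\|_w\le8L/\kappa~,\qquad\|\bar\varphi(x)-\varphi(\hat x)\|_w\le Ls(m+1/\kappa+2)\le1/100~.
\end{equation}
The first inequality uses $\varphi(o)=0$, and the second uses $\|\xi\|\le s(m+1/\kappa)$.

\paragraph{The measures.}
View each edge of $G$ as a segment in $Q$, and cut it into pieces of $\|\cdot\|$-length at most $s$. Let $\Omega$ be the set of all pieces, where pieces of different edges are regarded as distinct. A piece $\omega$ belongs to an edge $e(\omega)$ and has length $|\omega|$. Its location $z_\omega$ is the projection of its midpoint to $K_1$. Let $\chi:\R^d\to[0,1]$ be smooth, with $\chi(u)=1$ for $|u|\le1/4$, with $\chi(u)=0$ for $|u|\ge1/2$, and with $|\nabla\chi|\le8$. Set
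\[
\mu_\omega(x)=|\omega|\cdot\bar\varphi_{e(\omega)}(x)\cdot\chi(z_\omega-x)~.
\]
Condition (b) of Lemma~\ref{lem:main} is immediate. By \eqref{eq:grad} and \eqref{eq:close}, condition (a) holds with $\tau=67L/\kappa^2$.

For (c), let $|x|<2$. By \eqref{eq:noshort}, the path $P_{\hat x}$ has length at least $1-s$. Traverse it at unit speed, and for $t\le1/10$ let $\omega(t)$ be the piece visited at time $t$. By \eqref{eq:proj},
\[
|z_{\omega(t)}-z_{\omega(t')}|\le|t-t'|+s+2\sigma/\kappa\le|t-t'|+d^{-2}~,
\]
so this defines a trace $\nu$. Similarly $|z_{\omega(t)}-x|\le1/4$. Since the path is simple, $\nu_\omega\le|\omega|$. If $\nu_\omega>0$ then $\varphi_{e(\omega)}(\hat x)=1$, and therefore
\[
(\nu_\omega-\mu_\omega(x))_+\le|\omega|\cdot\big(\varphi_{e(\omega)}(\hat x)-\bar\varphi_{e(\omega)}(x)\big)~.
\]
By \eqref{eq:close}, these terms sum to at most $1/100$. Lemma~\ref{lem:main} now gives $67L/\kappa^2>d^2/(10^8J^4)$.\qed

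\subsection{Proof of Lemma~\ref{lem:main}}\label{sec:lemma}

Suppose that the lemma fails. By increasing $\tau$, we may assume that $\tau=d^2/(10^8J^4)$, so that $1\le\tau\le d^2$. Let $\mathbb B$ be the closed unit ball of $\R^d$. We will construct a Lipschitz map $\Psi:\mathbb B\to\R^d$ with
\begin{equation}\label{eq:goal}
|\Psi(x)-x|\le1/2\ \text{ everywhere,}\qquad|\det D\Psi(x)|<2^{-d}\ \text{ almost everywhere.}
\end{equation}
No such map exists. Indeed, if $|y|\le1/2$ then $x\mapsto y+x-\Psi(x)$ maps $\mathbb B$ to itself, so by Brouwer's theorem $y\in\Psi(\mathbb B)$. The area formula then gives $2^{-d}\vol(\mathbb B)\le\int_{\mathbb B}|\det D\Psi|$.

The parameters of the construction are, for $0\le j\le J$,
\[
\eta_j=2^{-j}~,\qquad\theta_j=\frac{\eta_j}{200J}~,\qquad r_j=40J\eta_j~,\qquad\Gamma=\frac{d}{10^5J^3}~.
\]
Note that $1/(2d)\le\eta_J\le1/d$, that $\theta_j\ge d^{-2}$, and that $\Gamma\ge1$.

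\paragraph{Hashing.}
For $1\le j\le J$, define a random partition of $\R^d$ into {\em buckets} as follows. Take $20J$ independent standard Gaussian vectors $\gamma$. For each of them, take an independent, uniformly shifted partition of $\R$ into intervals of length $20J\eta_j$. Two points share a bucket if, for every $\gamma$, their inner products with $\gamma$ lie in the same interval. For all $z,z'\in\R^d$,
\begin{align}
\Pr[z,z'\text{ are in different buckets}]&\le|z-z'|/\eta_j~,\label{eq:near}\\
\Pr[z,z'\text{ are in the same bucket}]&\le d^{-20}\qquad\text{if }|z-z'|\ge r_j~.\label{eq:far}
\end{align}
For \eqref{eq:near}, one vector separates the points with probability at most $\E|\langle\gamma,z-z'\rangle|/(20J\eta_j)\le|z-z'|/(20J\eta_j)$. For \eqref{eq:far}, one vector keeps them together with probability at most $\Pr[|N(0,1)|\le1/2]\le1/2$. An element of $\Omega$ belongs to the bucket of its location.

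\paragraph{Discarding light buckets.}
Fix $1\le j\le J$ and write $\theta=\theta_j$. Let $h:\R_+\to\R_+$ satisfy $h(0)=0$ and $h'(u)=\min\{1,(u/\theta-1)_+\}$, and let $g(u)=h(u)/u$, with $g(0)=0$. Since $h$ is convex, $g$ is nondecreasing. Also $g$ is continuously differentiable, $g=g'=0$ on $[0,\theta]$, and
\begin{equation}\label{eq:g}
g(u)+ug'(u)=h'(u)\le1~,\qquad g'(u)\le1/\theta~,\qquad u-h(u)\le\min\{u,2\theta\}~.
\end{equation}
For $a\in\R_+^\Omega$, let $u_\omega(a)$ be the total $a$-mass in the random bucket containing $\omega$. Define $T_j:\R_+^\Omega\to\R_+^\Omega$ by
\[
(T_ja)_\omega=a_\omega\cdot\E\,g\big(u_\omega(a)\big)~.
\]
As $\Omega$ is finite, the expectation is a finite convex combination. We have $T_ja\le a$ coordinatewise. For a fixed partition, the partial derivative of $a_\omega g(u_\omega(a))$ with respect to $a_{\omega'}$ is nonnegative, and the sum of these derivatives over $\omega$ is $h'(u_{\omega'}(a))\le1$. So the Jacobian matrix of $T_j$ is nonnegative, with column sums at most $1$. It follows that $T_j$ is monotone and is $1$-Lipschitz in $\ell_1$.

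Let $\mu^0=\mu$ and $\mu^j=T_j\circ\mu^{j-1}$, and let $M_j(x)=\|\mu^j(x)\|_1$. Every $\mu^j$ is continuously differentiable and satisfies (b). By the chain rule and the bound on the column sums, it also satisfies (a). In particular $|\nabla M_j|\le\tau$. The next lemma says that the trace survives.

\begin{lemma}\label{lem:survive}
$M_j(x)\ge1/20$ for all $j$ and $x$.
\end{lemma}
\begin{proof}
Let $\nu$ be a trace and let $0\le a\le\nu$. We claim that $\|a\|_1-\|T_ja\|_1\le1/(50J)$. By \eqref{eq:g}, this loss is at most the expected sum, over all buckets, of the minimum of $2\theta_j$ and the $\nu$-mass of the bucket.

Put $\delta=d^{-2}$, and split $[0,1/10]$ into $\lceil1/(10\delta)\rceil$ intervals of length at most $\delta$. Mark the bucket of $\omega(t)$ for each left endpoint $t$. The locations at consecutive left endpoints are within $2\delta$ of each other. By \eqref{eq:near}, the expected number of marked buckets is at most $1+(1/5+2\delta)/\eta_j\le1/\eta_j$. These buckets contribute at most $2\theta_j/\eta_j=1/(100J)$ in expectation. For any time $t$, the element $\omega(t)$ lies in an unmarked bucket with probability at most $2\delta/\eta_j\le4/d$. So the unmarked buckets contribute at most $1/(100J)$ as well, proving the claim.

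Hence $\|T_j\cdots T_1\nu\|_1\ge1/10-1/50$. Take $\nu$ as in (c). The coordinatewise minimum of $\nu$ and $\mu(x)$ is within $1/100$ of $\nu$ in $\ell_1$. As the maps $T_i$ are monotone and $1$-Lipschitz, $M_j(x)\ge1/10-1/50-1/100\ge1/20$.
\end{proof}

\paragraph{Barycenters.}
Define $\Psi_j(x)=\sum_\omega\mu^j_\omega(x)z_\omega/M_j(x)$. By (b) we have $|\Psi_j(x)-x|\le1/2$, and differentiating gives
\begin{equation}\label{eq:der}
D\Psi_j=\frac1{M_j}\sum_\omega(z_\omega-\Psi_j)\,(\nabla\mu^j_\omega)^{\top}~.
\end{equation}
A nonnegative differentiable function has zero gradient wherever it vanishes. So only terms with $|z_\omega-x|\le1/2$, and hence with $|z_\omega-\Psi_j|\le1$, contribute to \eqref{eq:der}. Therefore
\begin{equation}\label{eq:crude}
\|D\Psi_j\|_*\le\tau/M_j\le20\tau~.
\end{equation}
For $j\ge1$ there is a much better bound outside a subspace.

\begin{lemma}\label{lem:split}
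For $1\le j\le J$ and every $x$, we can write $D\Psi_j(x)=A_j+B_j$, where
\[
{\rm rank}\,A_j\le\frac{2M_{j-1}(x)}{\theta_j}~,\qquad\|B_j\|_*\le\frac{81J\eta_j\tau}{M_j(x)}~.
\]
\end{lemma}
\begin{proof}
Let $a=\mu^{j-1}(x)$. Call $\omega$ {\em dense} if the elements located within distance $r_j$ of $z_\omega$ have total $a$-mass at least $\theta_j/2$, and {\em sparse} otherwise.

If $\omega$ is sparse and $u_\omega(a)>\theta_j$, then its bucket contains mass more than $\theta_j/2$ at distance more than $r_j$ from $z_\omega$. By \eqref{eq:far} and Markov's inequality, this has probability at most $2d^{-20}\tau/\theta_j\le2d^{-16}$. Outside this event both $g$ and $g'$ vanish at $u_\omega(a)$. The mass of a bucket, as a function of $x$, has gradient of length at most $\tau$. So by \eqref{eq:g},
\[
|\nabla\mu^j_\omega(x)|\le2d^{-16}\big(|\nabla\mu^{j-1}_\omega(x)|+a_\omega\tau/\theta_j\big)~.
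\]
Summing over the sparse elements,
\begin{equation}\label{eq:sparse}
\sum_{\omega\text{ sparse}}|\nabla\mu^j_\omega(x)|\le2d^{-16}(\tau+\tau^2/\theta_j)\le4d^{-10}\le\eta_j\tau~.
\end{equation}

Now take a maximal set $S$ of dense elements whose locations are more than $2r_j$ apart. The balls of radius $r_j$ around these locations are disjoint, so $|S|\le2M_{j-1}(x)/\theta_j$. Let $\Pi$ be the orthogonal projection onto the span of $\{z_\omega-\Psi_j(x):\omega\in S\}$. Set $A_j=\Pi\,D\Psi_j(x)$ and $B_j=D\Psi_j(x)-A_j$. For every dense $\omega$, the vector $z_\omega-\Psi_j(x)$ is within $2r_j$ of this span. By \eqref{eq:der} and \eqref{eq:sparse}, $\|B_j\|_*\le(2r_j\tau+\eta_j\tau)/M_j(x)\le81J\eta_j\tau/M_j(x)$.
\end{proof}

\paragraph{Choosing the scale.}
At each point we use, roughly, the first scale $j$ for which $M_j$ exceeds $\eta_j\Gamma$. Formally, let
\[
\beta_j=\min\Big\{1,\Big(\frac{M_j}{\eta_j\Gamma}-1\Big)_+\Big\}~,\qquad
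\lambda_j=\beta_j\prod_{i<j}(1-\beta_i)~,\qquad\Psi=\sum_{j=0}^J\lambda_j\Psi_j~.
\]
By Lemma~\ref{lem:survive}, $M_J\ge1/20\ge2\eta_J\Gamma$. Thus $\beta_J=1$ and $\sum_j\lambda_j=1$. It follows that $\Psi$ is Lipschitz on $\mathbb B$ and satisfies $|\Psi(x)-x|\le1/2$. Almost everywhere, all the $\beta_j$ are differentiable, $\sum_j\nabla\lambda_j=0$, and
\begin{equation}\label{eq:total}
D\Psi=\sum_j\lambda_jD\Psi_j+\sum_j(\Psi_j-x)(\nabla\lambda_j)^{\top}~.
\end{equation}
Fix such a point $x$. We have $|\nabla\beta_j|\le\tau/(\eta_J\Gamma)\le2d\tau$, so $|\nabla\lambda_j|\le2(J+1)d\tau$. Together with \eqref{eq:crude}, this bounds the operator norm of $D\Psi$ by $20\tau+(J+1)^2d\tau\le d^4$.

Consider an index $j$ with $\lambda_j(x)>0$. Then $M_j>\eta_j\Gamma$. If $j=0$, this and \eqref{eq:crude} give $\|D\Psi_0\|_*\le\tau/\Gamma$, and we put $A_0=0$ and $B_0=D\Psi_0$. If $j\ge1$, then also $\beta_{j-1}<1$, that is, $M_{j-1}<4\eta_j\Gamma$. In this case Lemma~\ref{lem:split} gives
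\[
{\rm rank}\,A_j\le1600J\Gamma~,\qquad\|B_j\|_*\le81J\tau/\Gamma~.
\]
The second sum in \eqref{eq:total} has rank at most $J+1$. Hence $D\Psi=A+B$, where $B=\sum_j\lambda_jB_j$ and
\[
q:={\rm rank}\,A\le1600J^2\Gamma+J+1\le\frac{d}{40J}~,\qquad\|B\|_*\le\frac{81J\tau}{\Gamma}\le\frac d8~.
\]
By Weyl's inequality, the $(q+i)$-th largest singular value of $D\Psi$ is at most the $i$-th largest singular value of $B$. We bound the first $q$ singular values of $D\Psi$ by $d^4$, and the product of the others by the inequality of arithmetic and geometric means. As $q\le d/10$,
\[
|\det D\Psi|\le d^{4q}\Big(\frac{d/8}{d-q}\Big)^{d-q}\le2^{d/10}\cdot4^{-9d/10}<2^{-d}~.
\]
This establishes \eqref{eq:goal}, a contradiction.\qed

\section{The Lower Bound for Oblivious Network Design}

We now combine Theorem~\ref{thm:graph} with the equivalence theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
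Let $d$ be the largest integer with $d^{92d}\le n$, so that $d=\Theta(\log n/\log\log n)$. Let $G$ be the graph of Theorem~\ref{thm:graph}. Every path system of $G$ has routing distortion at least
\[
L=\Omega(d^2/\log^4d)=\Omega\big(\log^2n/(\log\log n)^6\big)~.
\]
The graph $G^+$ has at most $2(d^{13d})^7\le n$ vertices. We add pendant vertices to reach exactly $n$; they lie on no path between other vertices.

Given a $k$-path routing, choose for each vertex a path to $o$ that carries at least $1/k$ of its flow. Take the instance that Lemma~\ref{lem:leaves} gives for this path system. Its load is monotone and homogeneous, so the routing has cost at least $L/k$, while $\OPT\le2$. This proves the second part.

Given an arbitrary routing, choose for each vertex a path to $o$ in the support of its flow, and again take the instance of Lemma~\ref{lem:leaves}. Replace its load $\ell$ by $\ell'(F)=\ell(\{i:F_i>0\})$. This function is monotone and subadditive, and it agrees with $\ell$ on indicator vectors. So $\OPT\le2$ still holds, and the routing has cost at least $L$.
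\end{proof}

\begin{remark}
The theorem also holds for unweighted graphs. Round the weights of $G^+$ up to integer multiples of the smallest one, which changes all costs by a factor of at most $2$, and subdivide the edges. The number of vertices grows only polynomially.
\end{remark}

\section{Upper Bound on the Trade-off between Paths and Competitive Ratio}\label{sec:upper}

We finish by checking that both parts of Theorem~\ref{thm:main} are nearly tight. The construction is that of \cite{GHR06}, and the case $k=1$ is their theorem. The only change is that each flow is split among $k$ of their trees.

\begin{theorem}\label{thm:upper}
For every $n$-vertex graph and every integer $1\le k\le\log n$, there is a $k$-path oblivious routing with competitive ratio $O(\log^2n/k)$ on all loads that are monotone norms. For $k=1$ the bound holds for all load functions.
\end{theorem}

A {\em hierarchy} is a sequence $(\mathcal C_j)_{j\in\Z}$ of partitions of $V$, each refining the next, in which the clusters of $\mathcal C_j$ have $d_G$-diameter at most $8^j$, and $\mathcal C_j=\{V\}$ for large $j$. A vertex is {\em $\beta$-padded} if, for every $j$, its cluster in $\mathcal C_j$ contains the ball of radius $8^j/\beta$ around it. It is shown in \cite{GHR06,MN07} that for some $\beta=O(\log n)$ there is a random hierarchy in which each vertex is $\beta$-padded with probability at least $0.9$.

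\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By the Chernoff bound, there are $R=O(\log n)$ hierarchies, with $R\ge2\log n$, such that every vertex is $\beta$-padded in at least $3R/4$ of them. Assign to each pair of vertices $k$ hierarchies in which both are padded, and send $1/k$ of its flow through each of these, as follows.

Fix a hierarchy, and let $U$ be its set of padded vertices. Every cluster $C\in\mathcal C_j$ that meets $U$ gets a leader in $C\cap U$. Its {\em link} is a shortest path from this leader to the leader of the parent cluster, and has length at most $8^{j+1}$. A pair is routed along the links of the clusters that contain exactly one of its endpoints. These links form a walk between the endpoints, which we shorten to a path.

Given an instance, let $A_C$ be the set of commodities that use this hierarchy and have exactly one endpoint in $C$. By subadditivity, and by homogeneity if $k>1$, the hierarchy contributes at most $\frac1k\sum_j\sum_{C\in\mathcal C_j}8^{j+1}\ell(A_C)$ to the cost.

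Regard the edges as segments, and extend $d_G$ to their interior points. For $C\in\mathcal C_j$ meeting $U$, let $\psi_C(x)$ equal $1$ if $d_G(x,C\cap U)\le8^j/(4\beta)$, equal $0$ if $d_G(x,C\cap U)\ge8^j/(2\beta)$, and be linear in this distance in between. By padding, $C\cap U$ and $U\setminus C$ are more than $8^j/\beta$ apart. Hence $\psi_C$ vanishes on $U\setminus C$. Moreover, if $0<\psi_C(x)<1$ then the points of $U$ nearest to $x$ lie in $C$, and $8^j/(4\beta)<d_G(x,U)<8^j/(2\beta)$. This determines both $j$ and $C$. So at almost every point of an edge at most one function $\psi_C$ has nonzero slope, and this slope is at most $4\beta/8^j$. Integrating along an edge $e$ gives
\[
\sum_j\sum_{C\in\mathcal C_j}8^j\,\partial_e\psi_C\le4\beta\,w(e)~.
\]
By Lemma~\ref{lem:cut}, applied to each $A_C$ and $\psi_C$, the hierarchy contributes at most $32\beta\cdot\OPT/k$. The total cost is at most $32\beta R\cdot\OPT/k$.
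\end{proof}

\begin{corollary}
The optimal competitive ratio for oblivious network design on $n$-vertex graphs is $\log^{2-o(1)}n$. For monotone norm loads and $1\le k\le\log n$, the optimal ratio of $k$-path routings lies between $\Omega\big(\log^2n/(k(\log\log n)^6)\big)$ and $O(\log^2n/k)$.
\end{corollary}

{\small
\begin{thebibliography}{BCFHHR23}

\bibitem[AA97]{AA97} B.~Awerbuch and Y.~Azar. Buy-at-bulk network design. In {\em FOCS}, 1997.

\bibitem[ABN15]{ABN15} I.~Abraham, Y.~Bartal and O.~Neiman. Embedding metrics into ultrametrics and graphs into spanning trees with constant average distortion. {\em SIAM J. Comput.}, 44, 2015.

\bibitem[ABP92]{ABP92} B.~Awerbuch, A.~Baratz and D.~Peleg. Efficient broadcast and light-weight spanners. Technical report, Weizmann Institute, 1992.

\bibitem[Bar96]{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In {\em FOCS}, 1996.

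\bibitem[BCFHHR23]{BCFHHR23} C.~Busch, D.~Q. Chen, A.~Filtser, D.~Hathcock, D~E. Hershkowitz and R.~Rajaraman. One tree to rule them all: poly-logarithmic universal Steiner tree. In {\em FOCS}, 2023. arXiv:2308.01199.

\bibitem[BCK11]{BCK11} A.~Bhalgat, D.~Chakrabarty and S.~Khanna. Optimal lower bounds for universal and differentially private Steiner trees and TSPs. In {\em APPROX}, 2011. arXiv:1011.3770.

\bibitem[BFN19]{BFN19} Y.~Bartal, A.~Filtser and O.~Neiman. On notions of distortion and an almost minimum spanning tree with constant average distortion. {\em J. Comput. Syst. Sci.}, 105, 2019. arXiv:1609.08801.

\bibitem[COSS07]{COSS07} C.~Chekuri, G.~Oriolo, M.~G. Scutell\`a and F.~B. Shepherd. Hardness of robust network design. {\em Networks}, 50, 2007.

\bibitem[DIIM04]{DIIM04} M.~Datar, N.~Immorlica, P.~Indyk and V.~Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In {\em SoCG}, 2004.

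\bibitem[EM23]{EM23} A.~Erschler and I.~Mitrofanov. Assouad--Nagata dimension and gap for ordered metric spaces. {\em Comment. Math. Helv.}, 98, 2023.

\bibitem[ER09]{ER09} M.~Englert and H.~R\"acke. Oblivious routing for the $L_p$-norm. In {\em FOCS}, 2009.

\bibitem[Fil24]{Fil24} A.~Filtser. On sparse covers of minor free graphs, low dimensional metric embeddings, and other applications. arXiv:2401.14060, 2024.

\bibitem[FRT04]{FRT04} J.~Fakcharoenphol, S.~Rao and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. {\em J. Comput. Syst. Sci.}, 69, 2004.

\bibitem[GE05]{GE05} A.~Goel and D.~Estrin. Simultaneous optimization for concave costs: single sink aggregation or single source buy-at-bulk. {\em Algorithmica}, 43, 2005.

\bibitem[GG84]{GG84} A.~Garnaev and E.~Gluskin. On widths of the Euclidean ball. {\em Soviet Math. Dokl.}, 30, 1984.

\bibitem[GHR06]{GHR06} A.~Gupta, M.~T. Hajiaghayi and H.~R\"acke. Oblivious network design. In {\em SODA}, 2006.

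\bibitem[GOS11]{GOS11} N.~Goyal, N.~Olver and F.~B. Shepherd. Dynamic vs.\ oblivious routing in network design. {\em Algorithmica}, 61, 2011.

\bibitem[GP12]{GP12} A.~Goel and I.~Post. One tree suffices: a simultaneous $O(1)$-approximation for single-sink buy-at-bulk. {\em Theory of Computing}, 8, 2012.

\bibitem[Haj26]{Haj26} M.~Hajiaghayi. Logarithmic embeddings into probabilistic spanning trees for distances and capacities. arXiv:2611.05189, 2026.

\bibitem[IW91]{IW91} M.~Imase and B.~M. Waxman. Dynamic Steiner tree problem. {\em SIAM J. Discrete Math.}, 4, 1991.

\bibitem[JL84]{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.}, 26, 1984.

\bibitem[JLNRS05]{JLNRS05} L.~Jia, G.~Lin, G.~Noubir, R.~Rajaraman and R.~Sundaram. Universal approximations for TSP, Steiner tree, and set cover. In {\em STOC}, 2005.

\bibitem[Kas77]{Kas77} B.~S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 41, 1977.

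\bibitem[KRY95]{KRY95} S.~Khuller, B.~Raghavachari and N.~Young. Balancing minimum spanning trees and shortest-path trees. {\em Algorithmica}, 14, 1995.

\bibitem[MM16]{MM16} K.~Makarychev and Y.~Makarychev. Metric extension operators, vertex sparsifiers and Lipschitz extendability. {\em Israel J. Math.}, 212, 2016.

\bibitem[MN07]{MN07} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. {\em J. Eur. Math. Soc.}, 9, 2007.

\bibitem[VDPRV22]{VDPRV22} J.~Vander~Woude, P.~Dixon, A.~Pavan, J.~Radcliffe and N.~V. Vinodchandran. Geometry of rounding. arXiv:2211.02694, 2022.

\end{thebibliography}
}

\end{document}
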